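\documentclass[11pt, reqno, a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,amscd,mathrsfs}
\usepackage[margin=1.2in]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ad}{\mathbf{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\vx}{\mathbf{x}}
\newcommand{\vk}{\mathbf{k}}
\newcommand{\kb}{\bar{k}}
\newcommand{\ol}{\overline}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
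\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{ex}{Example}
\numberwithin{equation}{section}

\begin{document}
\title{From weak to strong approximation on torsors under tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective rationally connected variety over a number field and let $Y\to X$ be a torsor under a torus. The basic example is the punctured affine cone, whose integral points are the primitive solutions of the equations of $X$. We show that Colliot-Th\'el\`ene's conjecture on weak approximation is equivalent to the assertion that the Brauer--Manin obstruction controls strong approximation on every such $Y$. We prove this assertion unconditionally for all rational varieties $X$, and more generally when the universal torsors of $X$ are retract rational. For every rational variety over $\Q$ we then determine which unit multiples of a primitive solution can be approximated by primitive solutions. For a non-singular cubic form in five or more variables we show that all of them can.
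\end{abstract}

\section{Introduction}
Let $F_1,\dots,F_r$ be integral forms in $n$ variables defining a smooth projective variety $X$. We would like to know for which $m$ and $\vk$ the system
\begin{equation}\label{eq:problem}
F_1(\vx)=\dots=F_r(\vx)=0,\qquad \vx\equiv\vk\md{m}
\end{equation}
has a primitive solution $\vx\in\Z^n$. Weak approximation on $X$ does not settle this. It produces a primitive solution congruent to $d\vk$ for some unit $d$, but gives no control over $d$.

Lindqvist \cite{Lin17} found that $d$ matters already for one quadratic form in four variables. For instance $(0,1,1,1)$ is a zero of $x_1^2+x_2^2-x_3x_4$, but no primitive zero with $x_3>0$ is congruent to $3\cdot(0,1,1,1)$ modulo $4$. She asked when such behaviour occurs. Bright and Kok \cite{BK19} explained one of her examples by a Brauer--Manin obstruction on the punctured affine cone. Huang, Schindler and Shute \cite{HSS25} then proved, with an asymptotic formula, that this is the only obstruction for any non-split quadric surface. Our aim is to treat the same question for rationally connected varieties in general.

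The punctured cone is a torsor over $X$ under $\Gm$, and it is natural to allow any torus. Let $k$ be a number field with ad\`ele ring $\Ad$, and let $Y\to X$ be a torsor under a $k$-torus $T$. Write $Y(\Ad)^{\Br}$ for the set of adelic points orthogonal to $\Br(Y)$, and $T(k_\infty)^+$ for the identity component of $\prod_{v\mid\infty}T(k_v)$. We say that $Y$ \emph{has property} (SA) if
\[
T(k_\infty)^+\cdot Y(k)\quad\text{is dense in}\quad Y(\Ad)^{\Br}.
\]
This is strong approximation with Brauer--Manin obstruction away from the archimedean places, with some additional control at those places. For the cone over $\Q$ it says that the Brauer--Manin obstruction is the only obstruction to solving \eqref{eq:problem} with $\vx$ primitive and lying in a given open cone of $\R^n$. The case $T=1$ is the main open problem on rational points of rationally connected varieties.

\begin{conj}[Colliot-Th\'el\`ene \cite{CT03}, see also {\cite[\S2.1]{Wit18}}]
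If $W$ is a smooth projective rationally connected variety over $k$, then $W(k)$ is dense in $W(\Ad)^{\Br}$.
\end{conj}

For non-trivial $T$, results on strong approximation have relied either on a large group action or on the shape of the equations. The first kind includes tori \cite{Har08}, toric varieties \cite{CX18,Wei21}, and varieties with an open orbit under a connected linear group with connected stabilisers \cite{Cao18}. The second kind includes the quadrics above and cones over certain intersections of two quadrics \cite{WXZ24}. For some special families one can even remove a subset of codimension two; see \cite{Wan26,WXZ26,Zha26} for recent work. As far as we know there has been no result for a general rationally connected variety, even a conditional one, nor for a general rational variety.

Property (SA) imposes a condition at every prime, so it appears much stronger than the conjecture. Our first result is that it is not.

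\begin{thm}\label{thm:main}
Let $X$ be a smooth projective rationally connected variety over a number field $k$. Suppose that $W(k)$ is dense in $W(\Ad)^{\Br}$ for every smooth projective $k$-variety $W$ that is birational over $\kb$ to $X\times\PP^r$ for some $r$. Then every torsor under a torus over $X$ has property \textup{(SA)}.

In particular, Colliot-Th\'el\`ene's conjecture over $k$ is equivalent to property \textup{(SA)} for all torsors under tori over all smooth projective rationally connected $k$-varieties.
\end{thm}

For example, the cone over a smooth Fano complete intersection of dimension at least three has constant Brauer group. So for these varieties the conjecture implies that \eqref{eq:problem} has a primitive solution as soon as it has one in every $\Z_p$ and $X(\R)\neq\emptyset$.

Our second result is unconditional. Recall that a $k$-variety is \emph{retract rational} if the identity map of some dense open subset factors through an open subset of a projective space over $k$.

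\begin{thm}\label{thm:main2}
Let $X$ be a smooth projective rationally connected variety over a number field $k$. Suppose that $X$ is retract rational or, more generally, that every universal torsor over $X$ with an adelic point is retract rational. Then every torsor under a torus over $X$ has property \textup{(SA)}. Moreover, if $Y$ is a universal torsor over $X$, under the torus $T$, then $T(k_\infty)^+\cdot Y(k)$ is dense in the whole of $Y(\Ad)$.
\end{thm}

This applies to every smooth projective $k$-rational variety, and by \cite{CSS87} also to Ch\^atelet surfaces.

For cones the obstruction can be written down. We identify Dirichlet characters with the continuous characters of $\widehat\Z^*$, and with the elements of $H^1(\Q,\Q/\Z)=H^2(\Q,\Z)$. For a Galois-invariant class $H\in\Pic\ol X$ put
\[
\Phi(X,H)=\ker\big(H^2(\Q,\Z)\to H^2(\Q,\Pic\ol X)\big),
\]
where the map is induced by $1\mapsto H$. Given a primitive solution $\vx$, let $\Lambda(\vx)$ be the set of $u\in\widehat\Z^*$ with the following property. For every $m$ and every open cone $C\subset\R^n$ containing $\vx$, there is a primitive solution in $C$ congruent to $u\vx$ modulo $m$.

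\begin{cor}\label{thm:cor}
Let $X\subset\PP^{n-1}_\Q$ be a smooth rational variety with hyperplane class $H$, and let $\vx$ be a primitive solution of its equations. Then
\[
\Lambda(\vx)=\{u\in\widehat\Z^*:\ \chi(u)=1\text{ for all }\chi\in\Phi(X,H)\}.
\]
The same holds if $X$ is smooth and rationally connected, $\Br\ol X=0$, and the punctured cone has property \textup{(SA)}.
\end{cor}

For a quadric surface the only character that can occur is the quadratic character of Lindqvist's examples. Cubic surfaces can give cubic characters. With one more variable the obstruction disappears, and we can prove this although the hypersurface need not be rational.

\begin{thm}\label{thm:cubic}
Let $F$ be a non-singular integral cubic form in $n\ge5$ variables. Then $\Lambda(\vx)=\widehat\Z^*$ for every primitive zero $\vx$ of $F$. In particular, if the hypersurface $F=0$ satisfies weak approximation, then its punctured cone has property \textup{(SA)}.
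\end{thm}

The idea behind Theorem \ref{thm:main} is as follows. A rational point of $Y$ has a denominator, which is an id\`ele of $T$. We can clear the denominator without spoiling the congruences exactly when it is trivial in a certain ray class group. We construct a rationally connected variety $W\to Y$ on which enough functions become norms from the ray class field. Points of $Y$ that come from $W(k)$ then automatically have denominators of the right kind. The key fact is that $W$ has no Brauer classes beyond those of $Y$, so no new obstruction appears.

Norm equations of this shape are familiar from the theory of descent \cite{CS87} and from the work of Harpaz and Wittenberg \cite{HW16}, where strong approximation on them is used to prove weak approximation. We use them in the opposite direction. The device for choosing the twisting parameter in Lemma \ref{lem:c} is due to Cao and Xu \cite{CX18} and Wei \cite{Wei21}; see also \cite{WXZ24}.

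Our results are qualitative, and we do not count solutions. We also do not address the removal of subsets of codimension two.

\subsection*{Notation}
Varieties are geometrically integral, $\ol V$ denotes $V\times_k\kb$, and $\Br_1(V)$ is the kernel of $\Br(V)\to\Br(\ol V)$. The character group of a torus $T$ is $\widehat T$.

For a finite \'etale $k$-algebra $A$ we write $\A_A$ and $Q_A$ for the Weil restrictions of $\A^1$ and $\Gm$ from $A$ to $k$. Over $\kb$, the space $\A_A$ has one \emph{geometric coordinate} for each homomorphism $\sigma:A\to\kb$. The tori $Q_A$ are called \emph{quasi-trivial}. Their torsors over fields, and over $\OO_v$ for $v$ unramified in $A$, are trivial.

The letter $S$ denotes a finite set of places containing the archimedean ones. It is always large enough that the objects in question extend over the ring of $S$-integers, and $\cY$ denotes a smooth model of $Y$. A \emph{basic open set} of $Y(\Ad)$ is a non-empty set
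\[
\cU=\prod_{v\in S}U_v\times\prod_{v\notin S}\cY(\OO_v),
\]
with $U_v$ open, and compact if $v$ is finite. We may always enlarge $S$ without changing $\cU$. We use without comment that a dense Zariski open subset of a smooth variety meets every non-empty open set of its $k_v$-points.

\subsection*{Outline}
In Section \ref{sec:descent} we reduce to universal torsors under quasi-trivial tori. Section \ref{sec:norm} contains the two main ingredients, namely the choice of a twisting parameter and the computation of the Brauer group of $W$. Theorems \ref{thm:main} and \ref{thm:main2} and Corollary \ref{thm:cor} are proved in Section \ref{sec:proof}. In Section \ref{sec:ex} we compute some examples and prove Theorem \ref{thm:cubic}.

\section{The descent method}\label{sec:descent}
Let $X$ be smooth, projective and rationally connected. Then $\Pic\ol X$ is free of finite rank and $\Br\ol X$ is finite. Let $Y\to X$ be a torsor under $T$. For $\chi\in\widehat T$, the functions on $\ol Y$ with $f(ty)=\chi(t)f(y)$ are the sections of a line bundle $L_\chi$ on $\ol X$. The map $\chi\mapsto[L_\chi]$ is the \emph{type} of $Y$. By \cite{CS87}, see also \cite[Chapter 2]{Sko01}, there are exact sequences
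\begin{gather}
0\to\kb[Y]^*/\kb^*\to\widehat T\to\Pic\ol X\to\Pic\ol Y\to0,\label{eq:pic}\\
0\to H^1(k,T)\to H^1(X,T)\to\Hom_{\Gal(\kb/k)}(\widehat T,\Pic\ol X).\label{eq:type}
\end{gather}
We call $Y$ \emph{universal} if its type is an isomorphism, and we then identify $\widehat T$ with $\Pic\ol X$. Universal torsors exist if $X(\Ad)^{\Br}\ne\emptyset$; see \cite[\S6.1]{Sko01}.

If $V'\to V$ is a $\Gm$-torsor over a smooth variety, then $V'$ is the complement of the zero section in a line bundle. Homotopy invariance and purity for the Brauer group \cite{CTS21} give an exact sequence
\begin{equation}\label{eq:res}
0\to\Br(V)\to\Br(V')\to H^1(V,\Q/\Z).
\end{equation}

\begin{lem}\label{lem:finite}
If $Y$ is universal, then $H^1(\ol Y,\Z/m)=0$ for all $m$, and $\Br(Y)$ is finite modulo constant classes.
\end{lem}
\begin{proof}
A basis of $\widehat T$ presents $\ol Y\to\ol X$ as a tower of $\Gm$-torsors. By \eqref{eq:pic}, every stage has only constant units and a torsion-free Picard group. By the Kummer sequence its $H^1$ with coefficients in $\Z/m$ vanishes. Hence \eqref{eq:res} shows that $\Br\ol Y=\Br\ol X$, which is finite. Finally, $\Br_1(Y)$ consists of constant classes because $\kb[Y]^*=\kb^*$ and $\Pic\ol Y=0$.
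\end{proof}

Suppose that a torus $T_0$ acts on a smooth variety $V$ by $\rho:T_0\times V\to V$. A class $b\in\Br(V)$ is \emph{invariant} if $\rho^*b-\mathrm{pr}_2^*b$ comes from $\Br(T_0)$. We need the following case of Cao's descent theorem.

\begin{thm}[{\cite[Th\'eor\`eme 5.9]{Cao18}}]\label{thm:cao}
Let $V\to Y$ be a torsor under a torus $T_0$ over a smooth $k$-variety. Every point of $Y(\Ad)^{\Br}$ lifts to an adelic point of some twist $V^\sigma$, with $\sigma\in H^1(k,T_0)$, that is orthogonal to all invariant classes in $\Br(V^\sigma)$.
\end{thm}

We also use that a torsor $R$ under a torus $T$ over $\Spec k$ has property (SA), even with $\Br_1(R)$ in place of $\Br(R)$. This combines the Hasse principle of Sansuc \cite{San81} with the theorem of Harari \cite{Har08}.

\begin{lem}\label{lem:universal}
If every universal torsor over $X$ has property \textup{(SA)}, then so does every torsor under a torus over $X$.
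\end{lem}
\begin{proof}
Let $Y$ be a $T$-torsor and let $(y_v)\in Y(\Ad)^{\Br}$. Then $X(\Ad)^{\Br}\neq\emptyset$, so there is a universal torsor $Y_0$, under a torus $T_0$. Apply Theorem \ref{thm:cao} to $Y\times_XY_0\to Y$. After twisting $Y_0$, we can lift $(y_v)$ to an adelic point of $Y\times_XY_0$ that is orthogonal to the invariant classes.

Let $\lambda:T_0\to T$ be dual to the type of $Y$. By \eqref{eq:type} there is a $T$-torsor $R$ over $k$ such that $Y=(Y_0\times R)/T_0$, where $g\in T_0$ acts by $(g,\lambda(g)^{-1})$. Thus $Y\times_XY_0=Y_0\times R$, and the projection $q$ to $Y$ satisfies
\begin{equation}\label{eq:equiv}
q(gy_0,tr)=\lambda(g)\,t\,q(y_0,r)\qquad(g\in T_0,\ t\in T).
\end{equation}

Classes in $\Br_1(R)$ are invariant. Indeed $\Br_1(T_0\times R)$ is generated by $\Br_1(T_0)$ and $\Br_1(R)$ by \cite[Lemme 6.6]{San81}, and one restricts to $\{1\}\times R$. Classes in $\Br(Y_0)$ are also invariant. To see this, note that $H^1(\ol Y_0,\mu_m)=0$. The Leray spectral sequence for $T_0\times Y_0\to T_0$ and smooth base change then give an exact sequence
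\[
H^2(T_0,\mu_m)\to H^2(T_0\times Y_0,\mu_m)\to H^2(\{1\}\times\ol Y_0,\mu_m).
\]
For any $b\in H^2(Y_0,\mu_m)$, the class $\rho^*b-\mathrm{pr}_2^*b$ vanishes in the last group, so it comes from the first.

The lifted point therefore lies in $Y_0(\Ad)^{\Br}\times R(\Ad)^{\Br_1}$. We approximate it in each factor and apply $q$, using \eqref{eq:equiv}.
\end{proof}

Next we change the base so that the torus becomes quasi-trivial. Let $Y$ and $Y'$ be torsors under $T$ and $T'$, possibly over different bases. Call $Y$ a \emph{retract} of $Y'$ if there are morphisms $i:Y\to Y'$ and $r:Y'\to Y$ with $ri=\mathrm{id}$, where $r$ is equivariant for some homomorphism $T'\to T$. Morphisms preserve Brauer--Manin sets. Hence property (SA) passes from $Y'$ to $Y$, and so does density in the set of all adelic points.

We will use the following construction twice. Let $\{D_j\}$ be a finite Galois-stable set of prime divisors on $\ol V$, with $V$ smooth, and let $A$ be the corresponding \'etale algebra. These divisors define an effective divisor on $V_A$. Weil restriction of the associated $\Gm$-torsor gives a $Q_A$-torsor over $V$, together with an equivariant map $e$ from it to $\A_A$. The geometric coordinate $e_j$ has as its divisor the inverse image of $D_j$, and $e$ trivialises the torsor away from the $D_j$. We call this the torsor \emph{attached to} $\{D_j\}$.

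\begin{lem}\label{lem:retract}
Every universal torsor $Y\to X$ is a retract of a universal torsor $Y_1\to V$ under a quasi-trivial torus, where $V$ is a smooth projective compactification of $Y$.
\end{lem}
\begin{proof}
Choose $V$ so that $Y\to X$ extends to $V\to X$ and $\ol V\setminus\ol Y$ is a union of prime divisors $D_j$. As $\ol Y$ has constant units and trivial Picard group, the $D_j$ form a basis of $\Pic\ol V$. So the $Q_A$-torsor $Y_1$ attached to them is universal. The part of $Y_1$ above $Y$ is $Y\times Q_A$.

The $T$-torsor $V\times_XY$ over $V$ has a tautological section over $Y$. In a trivialisation near the generic point of $D_j$, this section is a rational map to $T$. Its order along $D_j$ is a cocharacter $\beta_j$ of $T$, independent of the trivialisation. The Galois group permutes the $\beta_j$ as it permutes the $D_j$, so $\psi(e)=\prod_j\beta_j(e_j)$ defines a $k$-homomorphism $Q_A\to T$.

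Define $r(y,e)=\psi(e)^{-1}y$ on $Y\times Q_A$, and view it as a rational section of the $T$-torsor $Y_1\times_XY$ over $Y_1$. Its order along the inverse image of each $D_j$ is zero. Since $Y_1$ is smooth and $T$ is affine, $r$ extends to all of $Y_1$. It is equivariant for $\psi^{-1}$, and we take $i(y)=(y,1)$. (Compare \cite[Proposition 1.2]{Wei21} and \cite[\S2.1]{Cao18} for similar extension arguments.)
\end{proof}

\begin{lem}\label{lem:ample}
Let $Y\to X$ be a universal torsor under a quasi-trivial torus. Then $Y$ is a retract of the universal torsor $Y\times(\A^3\setminus0)\to X\times\PP^2$. The group $\Pic(\ol X\times\PP^2)$ has a basis of very ample classes that is permuted by the Galois group.
\end{lem}
\begin{proof}
The first claim is clear. Let $\{D_j\}$ be a permuted basis of $\Pic\ol X$. Let $H$ be the sum of the hyperplane class of $\PP^2$ and a very ample class on $X$ defined over $k$. For large $N$, the classes $H$ and $D_j+NH$ form the required basis.
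\end{proof}

\section{The norm equations}\label{sec:norm}
We will study equations $s(y)=c\,N(z)$, where $s$ is a map from $Y$ to some $\A_A$ and $c\in A^*$ is a parameter. We first choose $c$ so that there are suitable local solutions. Then we compute the Brauer group.

\subsection*{The choice of $c$}
The next lemma is the familiar strong approximation theorem for affine space minus a subset of codimension two \cite{CX18,Wei21}, with an archimedean condition added. We write $\Ad_f$ for the finite ad\`eles and $k_\infty=k\otimes\R$.

\begin{lem}\label{lem:affine}
Let $Z\subset\A^d$ be closed of codimension at least two, possibly empty, and put $\Omega=\A^d\setminus Z$. Let $\cU\subset\Omega(\Ad_f)$ and $C\subset k_\infty^d$ be non-empty open sets, with $C$ stable under multiplication by $\R_{>0}$. Then some point of $\Omega(k)$ lies in both $\cU$ and $C$.
\end{lem}
\begin{proof}
We may assume that $\cU=\prod U_v$, where $U_v$ is the set of integral points of a fixed model for $v\notin S$. By weak approximation, choose $a_0\in\Omega(k)$ with $a_0\in U_v$ for all finite $v\in S$. Let $S_1$ be the finite set of finite places with $a_0\notin U_v$.

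The lines joining $a_0$ to points of $Z$ lie in a proper closed subset of $\A^d$. So we can choose $a_1\in k^d$ such that $a_1\in U_v$ for $v\in S_1$, such that $a_1-a_0\in C$, and such that $f(t)=a_0+t(a_1-a_0)$ defines a morphism $\A^1\to\Omega$. There is a finite set $S_2\supset S\cup S_1$ outside which $f(\OO_v)\subset U_v$.

Take $t_0\in\OO_k$ close to $1$ at the places of $S_1$ and close to $0$ at the other finite places of $S_2$. If $M$ is a sufficiently divisible positive integer, then $f(t_0+M)\in\cU$. Since $f(t_0+M)/M\to a_1-a_0$ in $k_\infty^d$, this point also lies in $C$ when $M$ is large.
\end{proof}

\begin{lem}\label{lem:c}
Let $Y$ be a smooth $k$-variety. Let $s:Y\to\A_A$ be a morphism such that the divisors of its geometric coordinates are distinct prime divisors of $\ol Y$. Then the following holds for all sufficiently large $S$.

For $v\in S$, let $y_v\in Y(k_v)$ be a point with $s(y_v)$ invertible, and let $G_v\subset(A\otimes k_v)^*$ be an open subgroup. Then there exist $c\in A^*$ and points $y_v\in\cY(\OO_v)$ for $v\notin S$ such that $s(y_v)/c$ lies in $G_v$ for $v\in S$ and is a unit for $v\notin S$.
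\end{lem}
\begin{proof}
The divisor of a coordinate $s_\sigma$ is geometrically irreducible over the field $\sigma(A)$. It has a dense open subset on which $ds_\sigma\ne0$ and the other coordinates do not vanish. By the Lang--Weil estimate and Hensel's lemma, we can take $S$ so large that $A$ is unramified outside $S$ and the following hold for $v\notin S$.
\begin{itemize}
\item There is $y\in\cY(\OO_v)$ such that $s(y)$ is a unit.
\item Let $w\mid v$ be a place of $A$ of degree one, and let $a$ lie in the maximal ideal of $\OO_w=\OO_v$. Then there is $y\in\cY(\OO_v)$ such that $s(y)$ equals $a$ at $w$ and is a unit at the other places above $v$.
\end{itemize}

Let $\Omega\subset\A_A$ be the open set where at most one geometric coordinate vanishes, with its obvious model outside $S$. Its complement has codimension at least two. Apply Lemma \ref{lem:affine}, taking for $C$ the connected component of $(A\otimes k_\infty)^*$ that contains $(s(y_v))_{v\mid\infty}$. We obtain $c\in A^*$ that lies in $s(y_v)G_v$ for $v\in S$ and is an integral point of $\Omega$ outside $S$.

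For $v\notin S$, at most one geometric coordinate of $c$ vanishes modulo $v$. If one does, then Frobenius fixes it. So either $c$ is a unit at $v$, or it fails to be a unit at a single place $w\mid v$, which has degree one. The two properties above provide $y_v$.
\end{proof}

\subsection*{The Brauer group}
Over $\kb$ a norm is a product of coordinates. We show that factoring functions in this way does not change the cohomology in low degree.

\begin{lem}\label{lem:coh}
Let $V$ be a smooth variety over $\kb$ with $H^1(V,\Z/m)=0$ for all $m$. Let $f_1,\dots,f_r$ be regular functions on $V$ whose zero loci $D_1,\dots,D_r$ are irreducible and non-empty. Suppose that at each point of $V$ the differentials of those $f_l$ that vanish are linearly independent. Given $d_1,\dots,d_r\ge1$, define $W\subset V\times\A^{d_1+\dots+d_r}$ by
\[
f_l=z_{l,1}\cdots z_{l,d_l}\qquad(1\le l\le r).
\]
Then $W$ is smooth and irreducible, and $H^i(V,\Z/m)\to H^i(W,\Z/m)$ is bijective for $i\le2$.
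\end{lem}
\begin{proof}
We use induction on $\sum(d_l-1)$. If this is zero then $W=V$. Otherwise assume that $d_1\ge2$, and define $V'\subset V\times\A^2$ by $ab=f_1$. Then $W$ is obtained in the same way from $V'$, the functions $b,f_2,\dots,f_r$ and the integers $d_1-1,d_2,\dots,d_r$. It is enough to check that these data satisfy the hypotheses, and that the cohomology of $V$ and $V'$ agrees in degrees at most $2$.

At a point of $V'$, consider the differential of $ab-f_1$ together with the differentials of those of $b,f_2,\dots,f_r$ that vanish. They are independent on $V\times\A^2$. If $b\neq0$ this is because only the first one involves $da$. If $b=0$ then $f_1=0$, and it follows from the hypothesis. Thus $V'$ is smooth of pure dimension $\dim V+1$, and the condition on differentials holds.

The variety $V'$ is the union of the open set $\{a\ne0\}=V\times\Gm$ and the smooth divisor $Z=\{a=0\}=D_1\times\A^1$, so it is irreducible. For $l\ge2$ the same argument applies to the zero locus of $f_l$ in $V'$, because $f_1$ does not vanish identically on $D_l$. The zero locus of $b$ is $D_1\times\A^1$.

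Finally, the map $V'\to V\times\A^1$ that forgets $b$ is an isomorphism over $V\times\Gm$. The scheme-theoretic inverse image of $V\times\{0\}$ is $Z$. We therefore get a map of Gysin sequences, with coefficients in $\Z/m$ and Tate twists omitted:
\[
\minCDarrowwidth14pt
\begin{CD}
H^{i-1}(V\times\Gm)@>>>H^{i-2}(V)@>>>H^i(V\times\A^1)@>>>H^i(V\times\Gm)@>>>H^{i-1}(V)\\
@|@VVV@VVV@|@VVV\\
H^{i-1}(V\times\Gm)@>>>H^{i-2}(Z)@>>>H^i(V')@>>>H^i(V\times\Gm)@>>>H^{i-1}(Z).
\end{CD}
\]
Let $i\le2$. The second vertical map is bijective because $Z$ is connected and non-empty. The last one is injective, for the same reason if $i\le1$, and because $H^1(V)=0$ if $i=2$. By the five lemma the middle map is bijective. As $H^i(V\times\A^1)=H^i(V)$, this completes the induction.
\end{proof}

\begin{prop}\label{prop:br}
Let $Y$ be a universal torsor. Let $s:Y\to\A_A$ be a morphism whose geometric coordinates satisfy the hypotheses of Lemma \ref{lem:coh} on $\ol Y$. Let $A'$ be a finite \'etale $A$-algebra containing $A$, let $c\in A^*$, and put
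\[
W=\{(y,z)\in Y\times\A_{A'}:\ s(y)=c\,N_{A'/A}(z)\}.
\]
Then $W$ is a smooth variety, it is birational over $\kb$ to $Y\times\PP^r$ for some $r$, and $\Br(Y)\to\Br(W)$ is surjective.
\end{prop}
\begin{proof}
By Lemma \ref{lem:finite}, we may apply Lemma \ref{lem:coh} to $\ol W\to\ol Y$. The generic fibre of this map is a split torus, which gives the claim about birationality. The Hochschild--Serre spectral sequences of $Y$ and $W$ with coefficients in $\mu_m$ agree in the rows $0$, $1$ and $2$. Hence $H^2(Y,\mu_m)\to H^2(W,\mu_m)$ is bijective. The group $\Br(W)$ is torsion and $H^2(W,\mu_m)$ maps onto its $m$-torsion, so the result follows.
\end{proof}

\section{Proof of main results}\label{sec:proof}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The reductions in Lemmas \ref{lem:universal}, \ref{lem:retract} and \ref{lem:ample} replace $X$ by a variety that is birational over $\kb$ to some $X\times\PP^r$, so they preserve the hypothesis. We may therefore assume that $\dim X\ge2$, that $Y$ is universal under $T=Q_E$ for an \'etale algebra $E$, and that the line bundle $L_\sigma$ of each geometric coordinate $\sigma$ of $Q_E$ is very ample.

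\emph{Step 1: the functions.} The morphisms $s:Y\to\A_E$ with $s(ty)=t\,s(y)$ form a $k$-vector space whose extension to $\kb$ is $\prod_\sigma H^0(\ol X,L_\sigma)$. Put $n=\dim X+1$. As $k$ is infinite, Bertini's theorem gives such morphisms $s_1,\dots,s_n$ for which the divisors of all the $s_{i,\sigma}$ on $\ol X$ are smooth, irreducible and transversal. In particular, for each $\sigma$ the sections $s_{1,\sigma},\dots,s_{n,\sigma}$ have no common zero. The map $s=(s_1,\dots,s_n):Y\to\A_{E^n}$ satisfies the hypotheses of Lemma \ref{lem:c} and Proposition \ref{prop:br}.

\emph{Step 2: the class field.} Let $\cU=\prod_{v\in S}U_v\times\prod_{v\notin S}\cY(\OO_v)$ be a basic open neighbourhood of a point of $Y(\Ad)^{\Br}$. We must find a point of $T(k_\infty)^+\cdot Y(k)$ in $\cU$. By Lemma \ref{lem:finite} the Brauer--Manin set is open, so we may assume that $\cU\subset Y(\Ad)^{\Br}$. Enlarge $S$ so that Lemma \ref{lem:c} applies to $s$ and the following hold outside $S$:
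\begin{itemize}
\item $E$ is unramified, and $\cY$ is a torsor over a projective model of $X$;
\item the $s_i$ extend to $\cY$, and for any $y\in\cY(\OO_v)$ and any place $w\mid v$ of $E$, some $s_i(y)$ is a unit at $w$.
\end{itemize}

For finite $v\in S$, let $G_v\subset T(k_v)$ be a compact open subgroup that preserves $U_v$. For $v\notin S$, let $G_v$ be the group of units of $E\otimes k_v$. Put $G=\prod_{v\nmid\infty}G_v$. Apply class field theory to each field factor of $E$. We obtain a finite \'etale $E$-algebra $F\supset E$, unramified outside $S$, such that
\begin{equation}\label{eq:cft}
N_{F/E}(\Ad_F^*)\subset E^*\cdot T(k_\infty)^+\cdot G .
\end{equation}

\emph{Step 3: a rational point on $W$.} For $v\in S$ choose $y_v\in U_v$ with $s(y_v)$ invertible. Apply Lemma \ref{lem:c}, taking as open subgroups the groups of local norms from $F^n$ to $E^n$. This gives $c=(c_i)\in(E^*)^n$ and completes $(y_v)$ to a point of $\cU$. Every $s_i(y_v)/c_i$ is a local norm from $F$. Outside $S$ it is a unit, and hence the norm of a unit. Therefore $(y_v)$ lifts to an adelic point of
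\[
W:\qquad s_i(y)=c_i\,N_{F/E}(z_i)\qquad(1\le i\le n).
\]

By Proposition \ref{prop:br}, every Brauer class on $W$ comes from $Y$. As $(y_v)\in Y(\Ad)^{\Br}$, the lift is orthogonal to $\Br(W)$. So its image in a smooth projective compactification of $W$ lies in the Brauer--Manin set, and the hypothesis of the theorem applies to that compactification.

Let $S'$ be the union of $S$ and the finitely many places at which some $c_i$ is not a unit. Approximating at the places of $S'$, we find $(y,z)\in W(k)$ with all $z_i$ invertible, such that $y\in U_v$ for $v\in S$ and $y\in\cY(\OO_v)$ for $v\in S'\setminus S$.

\emph{Step 4: clearing the denominator.} Let $v\notin S'$. The image of $y$ in $X$ is integral at $v$, because the model is projective. It lifts to a point $y_v^\circ\in\cY(\OO_v)$. Hence $y=t_vy_v^\circ$ with $t_v\in(E\otimes k_v)^*$, and we may take $t_v=1$ for almost all $v$. Given a place $w\mid v$ of $E$, choose $i$ such that $s_i(y_v^\circ)$ is a unit at $w$. The equation
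\[
t_v\,s_i(y_v^\circ)=s_i(y)=c_i\,N_{F/E}(z_i)
\]
shows that the $w$-component of $t_v$ is a unit times a norm. It is therefore a norm, since $F$ is unramified at $w$.

Put $t_v=1$ for $v\in S'$. The id\`ele $t=(t_v)$ is a norm from $F$. By \eqref{eq:cft} we can write $t=a\,t_\infty\,g$ with $a\in E^*=T(k)$, $t_\infty\in T(k_\infty)^+$ and $g\in G$. Consider $y'=a^{-1}y\in Y(k)$.
\begin{itemize}
\item At $v\notin S'$ we have $y'=g_vy_v^\circ\in\cY(\OO_v)$.
\item At finite $v\in S'$ we have $y'=g_vy$. This lies in $U_v$ if $v\in S$, and in $\cY(\OO_v)$ otherwise.
\item At the archimedean places we have $y'=t_\infty y$.
\end{itemize}
Thus $t_\infty^{-1}y'\in\cU$, as required.

The last assertion of the theorem follows, since property (SA) for $T=1$ is the conjecture.
\end{proof}

For Theorem \ref{thm:main2} we first treat blow-ups of projective space. Let $P\to\PP^d$ be a birational morphism, with $P$ smooth and projective and $d\ge1$. The hyperplane class and the exceptional divisors $D_j$ form a basis of $\Pic\ol P$. Let $Y_P$ be the fibre product over $P$ of the pull-back of $\A^{d+1}\setminus0$ and the torsor attached to $\{D_j\}$. This is a universal torsor under $Q_P=\Gm\times Q_A$, and it comes with a map $e:Y_P\to\A_A$.

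\begin{prop}\label{prop:blowup}
The set $Q_P(k_\infty)^+\cdot Y_P(k)$ is dense in $Y_P(\Ad)$.
\end{prop}
\begin{proof}
Let $\cU$ be a basic open set, with $S$ large enough for Lemma \ref{lem:c} to apply to $e$. For $v\in S$ choose $y_v\in U_v$ with $e(y_v)$ invertible. If $v$ is finite, let $G_v\subset Q_A(k_v)$ be an open subgroup preserving $U_v$. If $v$ is archimedean, let $G_v$ be the identity component. The lemma gives $c\in A^*$ and completes $(y_v)$ to a point of $\cU$. Multiplying each $y_v$ by $c/e(y_v)\in Q_A(k_v)$, we obtain a point of $Q_P(k_\infty)^+\cdot\cU$ that lies on the fibre $e^{-1}(c)$.

This fibre is $\A^{d+1}\setminus Z$, where $Z$ consists of the origin and the cone over the image of the $D_j$ in $\PP^d$. So $Z$ has codimension at least two. The factor $\Gm$ of $Q_P$ acts on the fibre by scaling. The adelic points of the fibre that lie in $Q_P(k_\infty)^+\cdot\cU$ thus form a non-empty open set, which is stable under $\R_{>0}$ acting at the archimedean places. By Lemma \ref{lem:affine} it contains a rational point.
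\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
We begin with a remark about an arbitrary smooth projective retract rational variety $V$. Resolving indeterminacy, we find $P\to\PP^d$ as above, a morphism $h:P\to V$ and a rational section $\iota$ of $h$. The section is defined outside a subset of codimension at least two. So $\iota^*$ is a Galois-equivariant retraction of $h^*:\Pic\ol V\to\Pic\ol P$. Dually, the map $\varphi$ from $Q_P$ to the torus with character group $\Pic\ol V$ is a split surjection.

Suppose that $X$ is retract rational and that $Y$ is universal under $T$. By the remark, $T$ is a direct factor of a quasi-trivial torus. Hence $T$ is retract rational and $H^1(k(X),T)=0$. So $Y$ is birational to $X\times T$ and is retract rational. Thus the first hypothesis of the theorem implies the second.

By Lemma \ref{lem:universal}, it remains to show that $T(k_\infty)^+\cdot Y(k)$ is dense in $Y(\Ad)$ when $Y$ is universal and retract rational. By Lemma \ref{lem:retract} it suffices to prove the corresponding statement for a universal torsor $Y_1\to V$ under a quasi-trivial torus $Q$, with $V$ retract rational.

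Take $P$, $h$, $\iota$ and $\varphi:Q_P\to Q$ as above. The $Q$-torsors $\varphi_*Y_P$ and $h^*Y_1$ over $P$ have the same type. Since $H^1(k,Q)=0$, they are isomorphic by \eqref{eq:type}. We obtain a $\varphi$-equivariant morphism $g:Y_P\to Y_1$ lying over $h$.

Let $y\in Y_1(k_v)$ lie over a point $x$ at which $\iota$ is defined. Then $\iota(x)$ lifts to $Y_P(k_v)$, because $Q_P$ is quasi-trivial. Since $\varphi$ is surjective on $k_v$-points, we can adjust the lift so that $g$ maps it to $y$. For almost all $v$, the variety $Y_P$ has integral points at $v$, and $g$ maps them to integral points. It follows that the inverse image under $g$ of any basic open set of $Y_1(\Ad)$ is non-empty. Proposition \ref{prop:blowup} now finishes the proof.
\end{proof}

To make the obstruction explicit, let $k=\Q$ and let $Y$ be a $\Gm$-torsor. For $y\in Y(\Q)$ and $u\in\widehat\Z^*$, write $u\cdot y$ for the adelic point with component $u_py$ at each prime $p$ and component $y$ at the real place.

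\begin{lem}\label{lem:cone}
Let $X$ be smooth, projective and rationally connected over $\Q$, with $\Br\ol X=0$. Let $Y\to X$ be a $\Gm$-torsor of type $H$ and let $y\in Y(\Q)$. Then $u\cdot y\in Y(\Ad)^{\Br}$ if and only if $\chi(u)=1$ for all $\chi\in\Phi(X,H)$.
\end{lem}
\begin{proof}
Write $Y=L\setminus X_0$, where $L$ is the total space of a line bundle and $X_0$ is its zero section. The class of $X_0$ in $\Pic\ol L=\Pic\ol X$ is $-H$. By \eqref{eq:res} we have $\Br\ol Y=0$. Hence (see \cite{CTS21})
\[
\Br(Y)=\ker\big(H^2(\Q,\ol\Q(L)^*)\to H^2(\Q,\Div\ol Y)\big).
\]
We have $\Div\ol L=\Div\ol Y\oplus\Z X_0$. So the divisor map sends $b\in\Br(Y)$ to a class $\chi_b\in H^2(\Q,\Z)$, which is, up to sign, the residue of $b$ along $X_0$. The sequence
\[
0\to\ol\Q(L)^*/\ol\Q^*\to\Div\ol L\to\Pic\ol L\to0
\]
is exact, and $H^3(\Q,\ol\Q^*)=0$. Therefore the characters $\chi_b$ that occur are exactly the elements of $\Phi(X,H)$.

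The fibre of $L$ through $y$ is an affine line that meets $X_0$ transversally. On it, $b$ is unramified away from the origin and has residue $\pm\chi_b$ there. Since $\Br(\A^1_\Q)=\Br(\Q)$, we get $b(ty)=b(y)\pm(\chi_b,t)$, where $(\chi_b,t)$ is the cyclic algebra. By class field theory, the sum of the local invariants of $b$ at $u\cdot y$ vanishes precisely when $\chi_b(u)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thm:cor}]
Let $Y$ be the punctured cone. By definition, $u\in\Lambda(\vx)$ if and only if $u\cdot\vx$ lies in the closure of $\R_{>0}\cdot Y(\Q)$. If $Y$ has property (SA), this closure is $Y(\Ad)^{\Br}$, and Lemma \ref{lem:cone} applies. If $X$ is rational, then $\Br\ol X=0$ and (SA) holds by Theorem \ref{thm:main2}.
\end{proof}

\section{Examples}\label{sec:ex}
The group $\Phi(X,H)$ is easy to compute when the Galois group permutes a basis of $\Pic\ol X$. Let the orbits correspond to number fields $K_j$, and let $H$ have coefficient $m_j$ on the $j$-th orbit. Then Shapiro's lemma gives
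\begin{equation}\label{eq:shapiro}
\Phi(X,H)=\{\chi:\ \chi^{m_j}\text{ becomes trivial over }K_j\text{ for every }j\}.
\end{equation}

\begin{ex}
Let $X$ be a smooth quadric surface with a rational point and determinant $D$. The two rulings form a basis of $\Pic\ol X$, their sum is $H$, and they are defined over $\Q(\sqrt D)$. If $D$ is a square, then $\Lambda(\vx)=\widehat\Z^*$. Otherwise $\Lambda(\vx)$ is the kernel of the quadratic character of $\Q(\sqrt D)$. This recovers the phenomenon of \cite{Lin17}, in agreement with \cite{HSS25}.
\end{ex}

\begin{ex}
Let $K$ be a sextic field and blow up $\PP^2$ at a general closed point with residue field $K$. The result is a smooth rational cubic surface. Its hyperplane class is three times the class of a line minus the six exceptional curves. By \eqref{eq:shapiro}, $\Phi(X,H)$ consists of the characters of order dividing three that become trivial over $K$. So $\Lambda(\vx)$ has index three if $K$ contains a cyclic cubic field, and equals $\widehat\Z^*$ otherwise. For $K=\Q(\zeta_7)$ we obtain a cubic form in four variables with
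\[
\Lambda(\vx)=\{u\in\widehat\Z^*:\ u\equiv\pm1\md{7}\}
\]
for every primitive zero $\vx$.
\end{ex}

Theorem \ref{thm:main2} also gives information about irrational varieties that receive enough maps from rational ones. This is how we treat cubic forms in more variables.

\begin{proof}[Proof of Theorem \ref{thm:cubic}]
Let $X\subset\PP^{n-1}$ be the hypersurface, $Y$ its punctured cone, and $x\in X(\Q)$ the point given by $\vx$. Fix $m$ and a unit $d$ modulo $m$. We will construct the following data:
\begin{itemize}
\item a smooth projective rational variety $P$ over $\Q$, a morphism $h:P\to X$, and a point $p\in P(\Q)$ with $h(p)=x$;
\item a curve on $\ol P$ of degree one with respect to $h^*H$, whose numerical class is defined over a number field $K$ that is linearly disjoint from $\Q(\zeta_m)$.
\end{itemize}

Suppose that this has been done. Intersection with the curve is a map $\Pic\ol P\to\Z$ that is equivariant for $\Gal(\ol\Q/K)$ and sends $h^*H$ to $1$. So every $\chi\in\Phi(P,h^*H)$ becomes trivial over $K$. In particular, $\Phi(P,h^*H)$ contains no non-trivial character modulo $m$. By duality there is $u\in\widehat\Z^*$, congruent to $d$ modulo $m$, on which all of $\Phi(P,h^*H)$ is trivial. Apply Lemma \ref{lem:cone} and Theorem \ref{thm:main2} to the torsor $P\times_XY$ and its point $(p,\vx)$, and then project to $Y$. This gives a primitive zero congruent to $d\vx$ modulo $m$ in any open cone containing $\vx$, as required.

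For the construction we use the following classical facts.
\begin{itemize}
\item The group $\Pic\ol X$ is generated by $H$, and the second fundamental form of $X$ is non-degenerate at a general point. So for general $w\in X$ the tangent section $X_w=X\cap T_wX$ is geometrically integral with a double point at $w$. Projection from $w$ shows that $X_w$ is rational over the field of definition of $w$.
\item The lines on $X$ through a general point $z$ form a smooth complete intersection $B_z$ of dimension $n-5$. If $n\ge6$, it is geometrically connected. If $n=5$, the $B_z$ are the general fibres of a geometrically irreducible cover of $X$ of degree six, because the surface of lines is irreducible \cite{CG72}.
\end{itemize}

Let $\Sigma=\{(w,y)\in X\times X:\ y\in X_w\}$. It is birational to $X\times\PP^{n-3}$. The set $X(\Q)$ is not thin by a theorem of Demeio \cite{Dem21}, and hence $\Sigma(\Q)$ is not thin by \cite{BFP14}. The fibre of $\Sigma$ over a general $y$ is cut out on $X$ by the polar quadric of $y$, which has rank at least $n-2\ge3$. This fibre is therefore not a sum of two hyperplane sections, so it is geometrically integral.

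Let $z$ be the third point of $X$ on the line through $x$ and $y$. The map $y\mapsto z$ is a birational involution of $X$. So the rational map $(w,y)\mapsto z$ from $\Sigma$ to $X$ is dominant, with geometrically irreducible generic fibre.

Choose $(w,y)\in\Sigma(\Q)$ general. Then $w$ and $z$ are general points of $X$, the point $y$ is smooth on $X_w$, and the line through $x$ and $y$ meets $X$ in exactly three points. Also $x\notin T_wX$, and consequently $z\notin T_wX$. If $n\ge6$, put $K=\Q$. If $n=5$, the cover of degree six stays geometrically irreducible when pulled back to $\Sigma$. By Hilbert irreducibility \cite[\S3.3]{Ser92} we can then also arrange that $B_z=\Spec K$, where $K\otimes\Q(\zeta_m)$ is a field.

Fix a vector representing $z$ and write
\[
F(\lambda z+\xi)=\lambda^2\ell(\xi)+\lambda q(\xi)+F(\xi).
\]
For general $\xi\in X$, the third point of $X$ on the line through $z$ and $\xi$ is $\ell(\xi)\xi-q(\xi)z$. Since $z\notin T_wX$, the subscheme $B=\{\ell=q=0\}$ of $X_w$ is isomorphic to $B_z$. It is smooth of codimension two and is cut out by two equations, so $X_w$ is smooth along $B$. The third point map therefore extends to a morphism from the blow-up of $X_w$ along $B$ to $X$. It maps the exceptional fibre over $\xi\in B$ isomorphically onto the line through $\xi$ and $z$.

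Let $P$ be a resolution of this blow-up that is an isomorphism over the smooth locus, and let $h:P\to X$ be the resulting morphism. Then $P$ is rational. The point $y$ does not lie on $B$, so it gives a point $p\in P(\Q)$, and $h(p)=x$. An exceptional fibre has degree one with respect to $h^*H$. Its numerical class is defined over $K$: for $n\ge6$ because $B$ is geometrically connected, and for $n=5$ because $B=\Spec K$. This completes the construction, and proves that $\Lambda(\vx)=\widehat\Z^*$.

Finally, suppose that $X$ satisfies weak approximation, and take an adelic point of $Y$. After scaling by a rational number, we may assume that its $p$-adic components are all primitive. Weak approximation gives a primitive zero that agrees with this point modulo $m$ up to a unit. After a change of sign if necessary, the zero is also close to it in real direction. What we have just proved removes the unit, so $Y$ has property (SA).
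\end{proof}

\end{document}
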